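# Frobenius operators beyond Noetherian anticanonical covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katzman, Schwede, Singh and Zhang described the ring of Frobenius operators $\mathcal F(E)$ of a normal ring in terms of its anticanonical cover. They deduced discreteness of $F$-jumping numbers when that cover is Noetherian. We characterize finite generation of $\mathcal F(E)$, and we replace the Noetherian hypothesis by sharp bounds on the dimension $\nu$ of the locus where it fails. The Frobenius complexity is finite if $\nu\le2$ and can be infinite if $\nu=3$. This settles the finiteness problem for Frobenius complexity in the negative. For graded rings, $F$-jumping numbers are discrete if $\nu\le1$ and can accumulate if $\nu=2$.

## 1. Introduction

Rings have prime characteristic $p$. We write $q=p^e$, and $\mu$ denotes the minimal number of generators.

Let $R$ be a normal domain of dimension $d\ge1$ that is either complete local, or $\mathbb N$-graded and finitely generated over a field $R_0$. Let $\omega$ be its canonical module. The *anticanonical cover* is $\mathcal R=\bigoplus_{n\ge0}\omega^{(-n)}$.

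In the complete case, let $E$ be the injective hull of the residue field. The structure theorem [KSSZ, Theorem 3.3] states that
$$
\mathcal F(E)\cong T=\bigoplus_{e\ge0}T_e,\qquad T_e=\mathcal R_{p^e-1},\qquad g*h=gh^{p^e}\quad(g\in T_e).
$$
Following Enescu and Yao [EY], put
$$
c_e=\mu\Big(T_e\Big/\sum_{0<a<e}T_a*T_{e-a}\Big),\qquad 
\operatorname{cx}_F(R)=\log_p\inf\{\rho>0: c_e=O(\rho^e)\}.
$$
The number $\operatorname{cx}_F(R)$ is the *Frobenius complexity*.

### Previous results

**Finite generation.** If $R$ is $\mathbb Q$-Gorenstein, then $\mathcal F(E)$ is finitely generated over $R$ exactly when the index is prime to $p$ ([KSSZ, Proposition 4.1] and [EY]). A Noetherian $\mathcal R$ does not suffice for finite generation [KSSZ, §5].

**Complexity.** The Frobenius complexity is finite if $\mathcal R$ is Noetherian or $d\le2$ [EY], and for standard graded rings [EP]. Further cases appear in [DM]. Montaño [Mo] recently obtained polynomial bounds for the number of generators of symbolic powers, and deduced finite complexity for the normal rings in his setting. The general problem, recorded in [DM], is whether the complexity is always finite.

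**Jumping numbers.** If $R$ is graded and $F$-finite and $\mathcal R$ is Noetherian, then the Cartier algebra is gauge bounded, so $F$-jumping numbers are discrete [KSSZ, Theorem 6.4]. Discreteness holds without the grading [CEMS], and also when $\mathcal R$ is finitely generated away from finitely many closed points [GS]. Zhang [Zh] related gauge boundedness to socle degrees of local cohomology. In general, $F$-jumping numbers can be irrational [Aj], and jumping numbers of de Fernex–Hacon multiplier ideals can accumulate [W].

### New results

Let $\nu(R)$ be the least dimension of a closed set $Z\subseteq\operatorname{Spec}R$ such that $\mathcal R$ is of finite type over the complement of $Z$. We put $\dim\emptyset=-1$.

The hypothesis of [KSSZ, Theorem 6.4] is $\nu=-1$, and that of [GS] is $\nu\le0$. Normality gives $\nu\le d-2$.

**Theorem A.** *Let $R$ be a complete normal local domain.*

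1. *If $\mathcal F(E)$ is finitely generated over $R$, then $\mathcal R$ is module-finite over $R[\mathcal R_N]$ for some $N$ prime to $p$. In particular, $\mathcal R$ is Noetherian.*
2. *Suppose that such an $N$ exists and that $R$ is $F$-finite. Let $Y=\operatorname{Proj}\mathcal R$, and let $s$ be the order of $p$ modulo $N$. Then $\mathcal F(E)$ is finitely generated if and only if each residue class modulo $s$ contains an $e\ge1$ for which the following map is surjective:*
$$
\theta_e:\bigoplus_{a=1}^{e}\ \bigoplus_{g\in T_a}F^{e-a}_*\mathcal O_Y(p^{e-a}-1)\longrightarrow F^e_*\mathcal O_Y(p^e-1),\qquad h\mapsto gh^{p^a}.
$$

**Theorem B.**

1. *If $R$ is a complete normal local domain with $\nu(R)\le2$, then $\operatorname{cx}_F(R)\le 2d-1$. This applies whenever $d\le4$.*
2. *For every prime $p$ and every function $h:\mathbb N\to\mathbb N$, there is an $F$-finite complete normal local domain of characteristic $p$ with $d=6$, $\nu=3$, and $c_e>h(e)$ for infinitely many $e$. In particular, the Frobenius complexity can be infinite.*

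**Theorem C.**

1. *Let $R$ be a normal $\mathbb N$-graded domain, finitely generated over an $F$-finite field $R_0$, with $\nu(R)\le1$. Then its Cartier algebra is gauge bounded, and the $F$-jumping numbers of every ideal have no limit point. This applies whenever $d\le3$.*
2. *Over every algebraically closed field of characteristic $p$, there is a normal graded domain with $d=4$ and $\nu=2$ containing a homogeneous element whose $F$-jumping numbers accumulate at $1$.*

Both bounds on $\nu$ are therefore optimal, as is the bound $d\le3$ in Theorem C. We do not decide whether the complexity is always finite when $d=5$.

Theorem C(2) is a characteristic $p$ counterpart of [W]. It is included to prove sharpness, and no priority is claimed for the accumulation phenomenon. I have seen only excerpts of [Mo] and [W], and no proof below depends on them.

## 2. Proof of Theorem A

**(1)** Suppose that $T$ is generated in degrees at most $e_0$. Put $N=\prod_{a=1}^{e_0}(p^a-1)$, which is prime to $p$.

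Let $\mathcal B$ be the integral closure of $R[\mathcal R_N]$ in the fraction field of $\mathcal R$. Since $R$ is excellent, $\mathcal B$ is a normal domain that is module-finite over $R[\mathcal R_N]$.

The ring $\mathcal B$ contains $\mathcal R_n$ whenever $n$ divides $N$. So it contains $\mathcal R_1$ and $T_1,\dots,T_{e_0}$. Since $g*h=gh^{p^a}$ for $g\in T_a$, it contains every $T_e$.

Fix $0\ne w\in\mathcal R_1$, and let $z\in\mathcal R_n$ with $n\ge1$. Write $p^e-1=nj+r$ with $0\le r<n$. Then $w^rz^j\in T_e$. Hence $w^nz^j\in\mathcal B$ for infinitely many $j$. It follows that $z$ has nonnegative value at every height one prime of $\mathcal B$, so $z\in\mathcal B$.

Thus $R[\mathcal R_N]\subseteq\mathcal R\subseteq\mathcal B$, which proves (1).

**(2)** The sets $D_+(f)$ with $f\in\mathcal R_N$ cover $Y$. So $\mathcal O_Y(N)$ is an ample line bundle, and $\mathcal O_Y(n)\otimes\mathcal O_Y(N)=\mathcal O_Y(n+N)$. Also $H^0(Y,\mathcal O_Y(n))=\mathcal R_n$ for $n\gg0$.

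Let $e'$ be a large multiple of $s$. Twist $\theta_e$ by the line bundle $\mathcal O_Y(p^{e'}-1)$ and take global sections. By the projection formula, the target is $T_{e+e'}$ and the image is
$$
\sum_{a=1}^eT_a*T_{e+e'-a}. \tag{2.1}
$$

Suppose $\theta_e$ is surjective. Its target is coherent, so finitely many summands already surject. Serre vanishing then shows that (2.1) equals $T_{e+e'}$ for all large $e'$ divisible by $s$. If this happens in every residue class, then $c_e=0$ for $e\gg0$, and $T$ is finitely generated.

Conversely, suppose $T$ is generated in degrees at most $e_0$. For every $e\ge e_0$, the sum (2.1) equals $T_{e+e'}$. The twisted target sheaf is globally generated for $e'\gg0$, so $\theta_e$ is surjective. ∎

If $R$ is $\mathbb Q$-Gorenstein, then $Y=\operatorname{Spec}R$, and invertibility of $\mathcal O_Y(N)$ says that the index divides $N$. So part (1) contains Enescu and Yao's solution of [KSSZ, Conjecture 4.2].

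## 3. Proof of Theorem B(1)

We use the following approximation here and in §5. Choose $Z$ as in the definition of $\nu(R)$. Its complement is quasi-compact. So for large $l$, the finitely generated algebra $\mathcal A=R[\mathcal R_1,\dots,\mathcal R_l]$ satisfies
$$
\operatorname{Supp}(\mathcal R_n/\mathcal A_n)\subseteq Z\qquad\text{for all }n. \tag{3.1}
$$

We also use linear growth of primary decompositions, due to Swanson [Sw] and in this form to Yao [Ya]:

> For ideals $I_1,I_2$ of a Noetherian ring, there is an integer $b$ such that each $I_1^{n_1}I_2^{n_2}$ has a primary decomposition in which every $P$-primary component contains $P^{b(n_1+n_2)}$.

We may assume $d\ge2$. Put $z=\min(2,d-2)$ and $c=d-z$. Then $\dim Z\le z$ and $c\ge2$. Identify $\omega^{(-1)}$ with a divisorial ideal $I$ of $R$, so that $\mathcal A_n\subseteq\mathcal R_n=I^{(n)}$ are ideals.

Choose a Noether normalization $A=k[[x_1,\dots,x_d]]\subseteq R$. Choose a system of parameters $f_1,\dots,f_c,s_1,\dots,s_z$ of $A$ such that the $f_i$ vanish on the image of $Z$.

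**Step 1: $\mathcal R_n/\mathcal A_n$ is a Tor module.** The ideal $J=(f_1,\dots,f_c)R$ has height at least two, and $\mathcal R_n$ is divisorial. So (3.1) gives $\mathcal R_n=\mathcal A_n:_RJ^\infty$.

Since $\mathcal A$ is finitely generated, there is an $N$ with $\mathcal A_{n+N}=\mathcal A_N\mathcal A_n$ for $n\gg0$. Thus every $\mathcal A_n$ has the form $\mathcal A_N^j\mathcal A_r$ with $j\le n$ and $r$ bounded. Linear growth now gives an integer $b$ with $J^{bn}\mathcal R_n\subseteq\mathcal A_n$ for all $n\ge1$.

Put $\bar A_n=A/(f_1^{bn},\dots,f_c^{bn})$. The Koszul resolution of $\bar A_n$ gives
$$
\mathcal R_n/\mathcal A_n=\big(0:_{R/\mathcal A_n}(f_1^{bn},\dots,f_c^{bn})\big)\cong\operatorname{Tor}^A_c(\bar A_n,R/\mathcal A_n). \tag{3.2}
$$

**Step 2: Betti numbers of $\mathcal A_n$.** Each $\operatorname{Tor}_i^A(k,\mathcal A)$ is a finitely generated graded module over $\mathcal A/\mathfrak m_A\mathcal A$. This ring has Artinian degree zero part. It has dimension at most $d$, because $\mathcal A$ is a domain of dimension $d+1$.

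Hence the Betti numbers of $\mathcal A_n$ over $A$ are $O(n^{d-1})$. The same then holds for $R/\mathcal A_n$.

**Step 3: counting generators.** Let $G_\bullet$ be the minimal $A$-free resolution of $R/\mathcal A_n$. Put $\Lambda=k[[s_1,\dots,s_z]]$. Since $A$ is finite and free over $k[[f_1,\dots,f_c,s_1,\dots,s_z]]$, the module $\bar A_n$ is free over $\Lambda$ of rank $O(n^c)$.

The cycles in $\bar A_n\otimes_AG_c$ form the kernel of a map of finite free $\Lambda$-modules. As $\Lambda$ is regular of dimension at most two, this kernel is free. Its rank is at most that of $\bar A_n\otimes_AG_c$, which is $O(n^{c+d-1})$.

By (3.2), this kernel surjects onto $\mathcal R_n/\mathcal A_n$. Therefore
$$
\mu(\mathcal R_n)\le\mu(\mathcal A_n)+\mu(\mathcal R_n/\mathcal A_n)=O(n^{2d-1}).
$$
Finally, $c_e\le\mu(\mathcal R_{p^e-1})$. ∎

## 4. Proof of Theorem B(2)

The construction uses line bundles that can be raised to $p$-adic powers. An exponent that is very well approximated by integers then forces very many generators. Gignac [Gi] used Liouville-type approximation in a similar spirit for intersection multiplicities. The quadric below is the one in Hartshorne's example [Ha].

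### 4.1. Line bundles with $p$-adic exponents

Let $k$ be algebraically closed of characteristic $p$, and put
$$
B=k[[x,y,x',y']]/(xy'-yx').
$$
This is a normal Gorenstein domain of dimension three.

Let $C$ be a smooth ordinary projective curve of genus two over $k$, with Jacobian $\mathrm{Jac}$. The formal group of $\mathrm{Jac}$ is $\widehat{\mathbb G}_m^2$. So we can write $O=\widehat{\mathcal O}_{\mathrm{Jac},0}=k[[s_1,s_2]]$, where the group law multiplies the coordinates $1+s_i$.

For $\lambda\in\mathbb Z_p$, define $O\to B$ by
$$
1+s_1\mapsto(1+x)^\lambda,\qquad 1+s_2\mapsto(1+y)^\lambda .
$$
Let $L_\lambda$ be the resulting pullback of the Poincaré bundle $\mathcal P$ to $C_B=C\times_k\operatorname{Spec}B$. Then $L_\lambda$ is trivial on the closed fiber, and $L_\lambda\otimes L_{\lambda'}\cong L_{\lambda+\lambda'}$. We omit pullbacks from the notation for line bundles.

**Lemma 4.1.** *Let $\lambda\neq0$ and $N=p^{v_p(\lambda)}$. Then $\mu_B\big(H^0(C_B,\omega_C\otimes L_\lambda)\big)=N+1$.*

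*Proof.* We have $h^0(\omega_C)=2$ and $h^1(\omega_C)=1$. So the cohomology of $\omega_C\otimes\mathcal P$ over $O$ is computed, compatibly with every base change, by a minimal complex $O^2\to O$.

In a tangent direction $\xi\in H^1(C,\mathcal O_C)$, the linear part of the differential is the cup product with $\xi$ from $H^0(\omega_C)$ to $H^1(\omega_C)$. This pairing is perfect by Serre duality. Hence the two entries of the differential generate the maximal ideal of $O$. After a change of basis, the differential is $(s_1,s_2)$.

Write $\lambda=N\lambda'$ with $\lambda'$ a unit. Then $(1+x)^\lambda-1=(1+x^N)^{\lambda'}-1$ is a unit times $x^N$, and likewise for $y$. Therefore
$$
H^0(C_B,\omega_C\otimes L_\lambda)\cong\ker\big((x^N,y^N):B^2\to B\big)\cong (x^N):_By^N.
$$
Parametrize the quadric by $(x,y,x',y')=(\alpha_1\beta_1,\alpha_2\beta_1,\alpha_1\beta_2,\alpha_2\beta_2)$. The colon ideal is generated by the monomials of $B$ divisible by $\alpha_1^N$. So it equals $(x,x')^N$, which has $N+1$ minimal generators. ∎

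### 4.2. The ring

Fix an integer $m\ge3$ prime to $p$. Fix $\gamma\in\mathbb Z_p$, to be chosen in §4.4, and put
$$
\lambda=(m-1)\gamma,\qquad D=\omega_C\otimes L_{-\lambda},\qquad G=\omega_C\otimes L_{-m\gamma}.
$$

On the closed fiber, $G^m$ restricts to $\omega_C^m$, which is very ample and has $H^1=0$. Choose a section of $\omega_C^m$ with reduced zero scheme, and lift it to $G^m$. Let $\pi:X\to C_B$ be the associated cyclic cover of degree $m$.

The scheme $X$ is flat and projective over $B$ with smooth connected closed fiber. So it is integral and smooth over $B$. The standard formulas for cyclic covers give
$$
\pi_*\mathcal O_X=\bigoplus_{i=0}^{m-1}G^{-i},\qquad \omega_{X/B}=\omega_C\otimes G^{m-1}=D^m .
$$

Let $V=\operatorname{Proj}_X\operatorname{Sym}(\mathcal O_X\oplus L_1)$ and $H=\mathcal O_V(1)\otimes D$. Then
$$
\omega_{V/B}=\mathcal O_V(-2)\otimes L_1\otimes D^m.
$$
The bundle $H$ is ample on the closed fiber $X_k\times\mathbb P^1$, and hence ample on $V$. So
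$$
S=\bigoplus_{j\ge0}H^0(V,H^j)
$$
is a normal domain of dimension six, finitely generated over $S_0=B$.

Let $R$ be the completion of $S$ at $\mathfrak m_B+S_+$. By excellence, $R$ is a normal domain of dimension six. It is $F$-finite because its residue field is $k$.

### 4.3. Its anticanonical modules

The open set $U=\operatorname{Spec}S\setminus V(S_+)$ is the $\mathbb G_m$-torsor $\operatorname{Spec}_V\bigoplus_{j\in\mathbb Z}H^j$. Its complement is $\operatorname{Spec}B$, which has dimension three and codimension three.

Since $U$ is smooth over the Gorenstein local ring $B$, the canonical module $\omega_S$ restricts on $U$ to $\omega_{U/B}$. This is the pullback of $\omega_{V/B}$. In particular $\omega_R$ is invertible off $V(S_+R)$, so $\nu(R)\le3$.

Fix $n\ge1$. By reflexivity, $M=\omega_S^{(-n)}$ is the graded module with components
$$
M_j=H^0(V,H^j\otimes\omega_{V/B}^{-n})=\bigoplus_{a=-n}^{j+n}H^0(X,D^{j-mn}\otimes L_a).
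$$
We draw two conclusions.

* If $j<mn$, then $M_j=0$, because the line bundles have negative degree on the generic fiber of $X\to\operatorname{Spec}B$.
* If $0\le a\le mn$, then $H^0(C_B,\omega_C\otimes L_{a-\lambda})$ is a direct summand of $M_{mn+1}$. This uses that $\mathcal O_{C_B}$ is a summand of $\pi_*\mathcal O_X$.

We have $\omega_R^{(-n)}=M\otimes_SR$. By graded Nakayama, $M$ is generated by $\mu(\omega_R^{(-n)})$ homogeneous elements. Only those of degrees $mn$ and $mn+1$ contribute to $M_{mn+1}$. Hence
$$
\mu_B(M_{mn+1})\le\beta\,\mu(\omega_R^{(-n)}),\qquad\text{where }\beta=\max\{1,\mu_B(S_1)\}.
$$
The constant $\beta$ does not depend on $n$. Lemma 4.1 now gives
$$
\mu(\omega_R^{(-n)})\ \ge\ \beta^{-1}p^{v_p(a-\lambda)}\qquad\text{for all integers }0\le a\le mn,\ a\ne\lambda. \tag{4.1}
$$

### 4.4. Choice of $\gamma$

Enlarging $h$, we may assume that it is nondecreasing and that $h(e)\ge e^e$. Choose integers $1\le e_1<e_2<\cdots$ with
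$$
p^{e_{i+1}-1}\ge\big(e_i\,h(e_i)\big)^{e_i},
$$
and put
$$
\gamma=\sum_{j\ge1}p^{e_j-1},\qquad a_i=(m-1)\sum_{j\le i}p^{e_j-1}.
$$
Then $0\le a_i\le m(p^{e_i}-1)$ and $e_{i+1}-1\le v_p(a_i-\lambda)<\infty$. Taking $n=p^{e_i}-1$ in (4.1) gives
$$
\mu(T_{e_i})\ge\beta^{-1}\big(e_i\,h(e_i)\big)^{e_i}. \tag{4.2}
$$

For each $a\ge1$, lift $c_a$ generators of $T_a/\sum_{0<b<a}T_b*T_{a-b}$ to $T_a$. We have $g*(rg')=r^{p^a}(g*g')$ for $g\in T_a$ and $r\in R$. By induction, $T_e$ is therefore generated as a left $R$-module by the words of degree $e$ in these lifts. So
$$
\mu(T_e)\le\sum_{b_1+\dots+b_j=e}c_{b_1}\cdots c_{b_j},
$$
where the sum runs over the $2^{e-1}$ compositions of $e$.

Suppose that $c_e\le h(e)$ for all large $e$. Then there is a $K\ge1$ with $c_e\le Kh(e)$ for all $e\ge1$. This gives $\mu(T_e)\le(2Kh(e))^e$, which contradicts (4.2) for large $i$.

Thus $c_e>h(e)\ge e^e$ infinitely often, and $\operatorname{cx}_F(R)=\infty$. Theorem B(1) forces $\nu(R)=3$. ∎

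For symbolic powers, the same arguments give the exact dimension threshold.

**Corollary 4.2.** *Let $I$ be a divisorial ideal in a complete normal local domain of characteristic $p$ and dimension $d$. If $d\le4$, then $\mu(I^{(n)})$ is bounded by a polynomial in $n$. For $d=5$ this can fail.*

*Proof.* The argument of §3 applies to any divisorial ideal, with $Z$ the singular locus. This proves the first claim.

For the second, take $D$ and $\gamma$ as above. Consider the five-dimensional normal ring $\bigoplus_{j\ge0}H^0(C_B,D^j)$, whose irrelevant ideal has height two. The modules $\bigoplus_jH^0(C_B,D^j\otimes L_n)$ are the reflexive powers of a rank one reflexive module. They vanish in negative degrees and equal $H^0(C_B,\omega_C\otimes L_{n-\lambda})$ in degree one.

Complete, and identify the rank one module with an ideal $I$. As in (4.1), $\mu(I^{(a_i)})$ is at least a fixed positive multiple of $e_i^{e_i}$. Since $a_i\le mp^{e_i}$, no polynomial bound holds. ∎

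## 5. Proof of Theorem C(1)

Write $R=A/\mathfrak p$, where $A=R_0[x_1,\dots,x_v]$ is positively graded with homogeneous maximal ideal $\mathfrak m$. Put $\sigma=\sum\deg x_i$, and give $\omega$ its canonical grading. We use two published facts, as in [KSSZ, Remark 6.3].

* If $\mathfrak p^{[q]}:\mathfrak p$ is generated in degrees $O(q)$, then the Cartier algebra is gauge bounded [KZ, Lemma 2.2].
* Gauge boundedness implies that $F$-jumping numbers have no limit point [Bl, Theorem 4.18].

Fedder's lemma and graded duality identify $(\mathfrak p^{[q]}:\mathfrak p)/\mathfrak p^{[q]}$ with $\mathcal R_{q-1}$, with degrees raised by $(q-1)\sigma$. So, as in the proof of [KSSZ, Theorem 6.4], it suffices to show that $\mathcal R_n$ is generated in degrees at most $Kn$ for some constant $K$. We adapt the comparison of ordinary and symbolic powers in [HHT].

The algebra $\mathcal A$ of (3.1) is bigraded. Present it as a quotient of $A[y_1,\dots,y_l]$, where each $y_i$ is bihomogeneous of positive $n$-degree. Take a finite bigraded free resolution.

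The $n$-th strand of this resolution is a free $A$-resolution of $\mathcal A_n$. For $n\ge1$, all of its generators have degree at most $Kn$, where $K$ is independent of $n$. Since
$$
H^i_{\mathfrak m}(\mathcal A_n)\cong\operatorname{Tor}^A_{v-i}\big(\mathcal A_n,H^v_{\mathfrak m}(A)\big),
$$
each $H^i_{\mathfrak m}(\mathcal A_n)$ vanishes in degrees greater than $Kn-\sigma$.

If $d=1$, then $\mathcal A=\mathcal R$. If $d\ge2$, then $\mathcal R_n$ is reflexive, so $H^0_{\mathfrak m}(\mathcal R_n)=H^1_{\mathfrak m}(\mathcal R_n)=0$. For $i\ge2$, the map $H^i_{\mathfrak m}(\mathcal A_n)\to H^i_{\mathfrak m}(\mathcal R_n)$ is surjective, because $\dim\mathcal R_n/\mathcal A_n\le1$. In all cases, every $H^i_{\mathfrak m}(\mathcal R_n)$ vanishes in degrees greater than $Kn-\sigma$.

Now use the Koszul spectral sequence
$$
H_j\big(x_1,\dots,x_v;H^i_{\mathfrak m}(\mathcal R_n)\big)\ \Longrightarrow\ H_{j-i}(x_1,\dots,x_v;\mathcal R_n).
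$$
The terms on the left vanish in degrees greater than $Kn$. So the same holds for $\mathcal R_n/\mathfrak m\mathcal R_n$. ∎

## 6. Proof of Theorem C(2)

We use the round nef cone of an abelian surface, as in [Ur] and [Aj]. The accumulation comes from the asymptote of a hyperbola, a mechanism that goes back to an example for graded families of ideals in [ELSV]; compare [W].

Recall that $\tau(f^t)$ is the smallest nonzero ideal $J$ such that
$$
\varphi\big(f^{\lceil t(q-1)\rceil}J\big)\subseteq J\qquad\text{for all }e\text{ and all }\varphi\in\operatorname{Hom}_R(F^e_*R,R).
$$
Its formation commutes with localization, and it is decreasing and right continuous in $t$ [BSTZ, Bl].

### 6.1. The ring

Let $(\Gamma,o)$ be an elliptic curve over an algebraically closed field $k$, and let $W=\Gamma\times\Gamma$. Put $F_1=\{o\}\times\Gamma$, $F_2=\Gamma\times\{o\}$, and $P=F_1+F_2-\Delta$, where $\Delta$ is the diagonal.

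Then $P\cdot F_i=0$ and $P^2=-2$. Since $W$ is an abelian surface, effective divisors on $W$ are nef, and for real coefficients
$$
\alpha F_1+\beta F_2+\delta P\ \text{ is ample}\iff \alpha>0\ \text{ and }\ \alpha\beta>\delta^2. \tag{6.1}
$$

The divisor $L=3(2F_1+2F_2+P)$ is very ample. Fix $r\ge1$ with $p\nmid r+1$. Let $\pi:V\to W$ be the cyclic cover of degree $r+1$ branched along a smooth member of $|(r+1)L|$. Then $V$ is a smooth connected surface with $K_V=r\pi^*L$.

For $u=(a,b)\in\mathbb Z^2$, put $H_u=3\pi^*(aF_1+bF_2)$, and set
$$
R=\bigoplus_{u\in\mathbb Z^2}H^0(V,H_u).
$$
Only $u\in\mathbb N^2$ contribute, so $a+b$ defines an $\mathbb N$-grading with $R_0=k$.

The ring $R$ is the ring of functions on the smooth variety $\operatorname{Spec}_V\bigoplus_{u\in\mathbb N^2}\mathcal O(H_u)$. This variety is proper over the product of two affine cones over the plane cubic $\Gamma$. So $R$ is a normal domain of dimension four, finite over the coordinate ring of that product.

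The preimage in $\operatorname{Spec}R$ of the product of the punctured cones is the $\mathbb G_m^2$-torsor $U=\operatorname{Spec}_V\bigoplus_{u\in\mathbb Z^2}\mathcal O(H_u)$. Its complement has codimension two. Frobenius duality on $U$ therefore gives
$$
\operatorname{Hom}_R(F^e_*R,R)=\bigoplus_{w\in\mathbb Z^2}H^0\big(V,(1-q)K_V+H_w\big).
$$
Let $\varphi_s$ be the map given by a section $s$ in the $w$-th summand. It sends $g\in R_{qu-w}$ to the Frobenius trace $\operatorname{Tr}^e(sg)\in R_u$. It kills the components whose degree is not congruent to $-w$ modulo $q$.

Put $\epsilon=(1,0)$. Let $f\in R_\epsilon$ be the pullback of a section of $\mathcal O_\Gamma(3o)$ with three distinct zeros. The ideals $\tau(f^t)$ are invariant under the torus $(k^\times)^2$, so they are bigraded.

### 6.2. Two estimates

**Lemma 6.1.** *If $0\le t<1$ and $\tau(f^t)_{(2r+1,b)}\ne0$, then $(1-t)(b-2r)>r^2$.*

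*Proof.* Put $\Theta_u=H_u-K_V-tH_\epsilon$. Let $J$ be the sum of the $R_u$ for which $\Theta_u$ is ample. This is a nonzero ideal of $R$.

Let $\ell=\lceil t(q-1)\rceil$. Suppose that $g\in R_{u'}\subseteq J$ and $0\ne\varphi_s(f^\ell g)\in R_u$, with $s$ in the $w$-th summand. Then $qu=u'+\ell\epsilon+w$, so
$$
q\Theta_u=\Theta_{u'}+\big((1-q)K_V+H_w\big)+\big(\ell-t(q-1)\big)H_\epsilon .
$$
The first term on the right is ample and the third is nef. The second is effective and is the pullback of a class on $W$. Pushing forward shows that a positive multiple of that class is effective, so it is nef.

Hence $\Theta_u$ is ample. By minimality, $\tau(f^t)\subseteq J$. Finally,
$$
\Theta_{(2r+1,b)}=3\pi^*\big((1-t)F_1+(b-2r)F_2-rP\big),
$$
and (6.1) gives the inequality. ∎

**Lemma 6.2.** *If $0\le t<1$, then $\tau(f^t)_{(2r+1,b)}\ne0$ for all large $b$.*

*Proof.* The branch curve is smooth and ample, so it is irreducible and is not a fiber. Hence we can choose $x\in V$ with $f(x)=0$ at which $\pi$ is étale.

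Let $D_i\equiv\pi^*F_i$ be the pullbacks of the two fibers through $\pi(x)$. Their local equations $y_1,y_2$ are regular parameters at $x$, and $f$ is a unit times $y_1$ there.

At the points of $U$ over $x$, the divisor of $f$ is smooth. Since $t<1$, the ideal $\tau(f^t)$ is trivial at those points. So there is a bihomogeneous $c\in\tau(f^t)$ with $c(x)\ne0$.

Put $u=(2r+1,b)$, $\ell=\lceil t(q-1)\rceil\le q-1$, and $w=qu-\ell\epsilon-\deg c$. Consider
$$
G_e=(1-q)K_V+H_w-(q-1-\ell)D_1-(q-1)D_2 .
$$
As $e\to\infty$, the numerical class of $G_e/q$ converges to
$$
\pi^*\big(2(1-t)F_1+(3b-6r-1)F_2-3rP\big).
$$
By (6.1), this class is ample for large $b$. Fix such a $b$. For $e\gg0$, the divisor $G_e$ is then globally generated, by Fujita vanishing and Castelnuovo–Mumford regularity.

Choose a section of $G_e$ that does not vanish at $x$. Multiply it by the canonical section of $(q-1-\ell)D_1+(q-1)D_2$. This gives $s\in H^0(V,(1-q)K_V+H_w)$ such that $sf^\ell c$ is a unit times $(y_1y_2)^{q-1}$ at $x$.

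The Frobenius trace of such an element is a unit at $x$. Hence $\varphi_s(f^\ell c)$ is a nonzero element of $\tau(f^t)_u$. ∎

### 6.3. Conclusion

Fix $0\le t<1$. By Lemma 6.2, there is a $b$ with $\tau(f^t)_{(2r+1,b)}\ne0$. By Lemma 6.1, $\tau(f^{t'})_{(2r+1,b)}=0$ for all $t'<1$ sufficiently close to $1$.

So every interval $(t,1)$ contains an $F$-jumping number of $f$, and these numbers accumulate at $1$. Theorem C(1) and the bound $\nu\le d-2$ give $\nu(R)=2$. ∎
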